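\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\Wg}{Wg}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Om}{\Omega}

\title{Word measures on unitary groups:\\ poles and primitive words in rank two}
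\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A primitive element of a free group induces the Haar measure on every compact group. Puder and Parzanchevski proved that symmetric groups detect all other words, and asked whether compact Lie groups do so as well. We show that in rank two they do: a word in $F_2$ which induces the Haar measure on $U(n)$ for infinitely many $n$ is primitive. The same holds for the orthogonal and symplectic groups.

The moments of a word measure on $U(n)$ are rational functions of $n$, and earlier work has concentrated on their decay at infinity. We study their poles. We show that the outermost pole is located by an algebraic invariant of the word, its width, and we express the residue as a sum of non-negative terms. In higher rank the proof applies to a class of words that we call balanced. The general case remains open.
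\end{abstract}

\tableofcontents

\section{Introduction}

Fix a free group $F_r$ of rank $r\ge2$ and a word $w\in F_r$. Substituting independent Haar-random elements of a compact group $G$ for the generators turns $w$ into a random element of $G$. Its law is the \emph{word measure} $\mu_{w,G}$. This law does not change when an automorphism is applied to $w$. In particular, a \emph{primitive} word, meaning a member of some basis, induces the Haar measure on every compact group.

Puder and Parzanchevski \cite{PP} proved that no other word induces the uniform measure on all symmetric groups. They asked whether compact Lie groups can take the place of the finite groups in this theorem \cite[Section 9]{PP}. The basic case is the following question, which Puder and Shomroni list as open, along with its orthogonal and symplectic versions \cite[Section 1.3]{PS}.

\begin{question}\label{q:main}
Suppose that $\mu_{w,U(n)}$ is the Haar measure for every $n$. Must $w$ be primitive?
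\end{question}

Two kinds of words are understood. Those in $[F_r,F_r]$ are detected by the determinant, and proper powers are detected by the limiting law of the trace \cite{MSS}. For the other words the main tool has been the expansion of moments in powers of $1/n$ found by Magee and Puder \cite{MP1}. Brodsky \cite{Bro} used it to bound the deviation of the second moment of the trace from its Haar value by $O(n^{2(1-\pi(w))})$, where $\pi(w)$ is the primitivity rank. Magee and de la Salle \cite{MdlS} and Ta Shma \cite{TS} obtained bounds for all stable irreducible characters. These results say that $\mu_{w,U(n)}$ is close to the Haar measure, whereas Question \ref{q:main} requires a proof that the two differ. The difficulty is that the terms of the expansion have both signs and may cancel. As far as we know, the question was open already for $r=2$.

We answer it for $r=2$, and for a class of words in every rank. To state the results we need two definitions. A \emph{marked graph} is a finite connected graph $\Om$ without leaves, together with an isomorphism $\pi_1(\Om)\cong F_r$. The conjugacy class of $w$ is represented in $\Om$ by a unique cyclically reduced closed path.

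\begin{define}
The \emph{width} $\wid(w)$ is the least number of times this path crosses an edge $e$, in either direction. The minimum is taken over all marked graphs $\Om$ and all edges $e$ of $\Om$.
\end{define}

\begin{example}
The width is $0$ exactly when $w$ lies in a proper free factor. It is never $1$, since a path which crosses some edge once represents a primitive word. The commutator $[x,y]\in F_2$ has width $2$. So does $x^ay^b$ when $|a|,|b|\ge2$, as one sees by using two loops joined by an edge.
\end{example}

\begin{remark}
If only roses are allowed, one gets the least number of occurrences of a letter in the automorphic orbit of $w$. That invariant appears in \cite{PW}. Here separating edges are needed too.
\end{remark}

\begin{define}
A \emph{petal graph} is a marked graph with one distinguished loop, the \emph{petal}, at every vertex. Its other edges are called \emph{links}. A word of width $d>0$ is \emph{balanced} if there is a petal graph in which it crosses every link exactly $d$ times.
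\end{define}

For instance, $w$ is balanced if all letters of some basis, with at most one exception, occur exactly $\wid(w)>0$ times in its cyclic reduction.

\begin{claim}\label{clm:rank2}
Every word of positive width in $F_2$ is balanced.
\end{claim}
\begin{proof}
Let $e$ be an edge of $\Om$ which realizes the width. Collapse a maximal forest of $\Om-e$. The path stays reduced and crosses $e$ as often as before. If $e$ does not separate $\Om$, we obtain a rose with two loops. Otherwise we obtain two loops joined by $e$. In both cases this is a petal graph whose only link is $e$.
\end{proof}

For a class function $f$ we write $\EE_w[f]=\int f\,d\mu_{w,U(n)}$. If $f$ is a polynomial in the traces of powers, this agrees for large $n$ with a rational function of $n$, which we denote by the same symbol. Let $H_k$ be the character of $\Sym^k(\CC^n)$, so that $H_1=\tr$. Since $H_k$ is irreducible, $|H_k|^2$ has Haar integral $1$.

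\subsection{Main results}

\begin{thm}\label{thm:prim}
Let $w$ be a non-primitive word in $F_2$, or a balanced word in $F_r$. Then $\mu_{w,U(n)}$ is the Haar measure for only finitely many $n$.
\end{thm}

This follows from a description of the poles of the moments.

\begin{thm}\label{thm:pole}
Let $w\in F_r$ be a balanced word of width $d$, and let $\ell$ be the number of links in a petal graph witnessing this.
\begin{enumerate}
\item For every $k\ge1$, all poles of $\EE_w[|H_k|^2]$ are integers of absolute value at most $kd-1$.
\item There is $k_0\ge1$ such that, for every positive multiple $k$ of $k_0$, the function $\EE_w[|H_k|^2]$ has a pole of order $\ell$ at $n=1-kd$.
\end{enumerate}
\end{thm}

In rank two the unitary word measures therefore determine the width of every word.

\begin{cor}\label{cor:width}
For every $w\in F_2$,
\[
\wid(w)=\max\Big\{\frac{1-n_0}{k}\ :\ k\ge1,\ n_0\text{ is a pole of }\EE_w[|H_k|^2]\Big\},
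\]
where the maximum of the empty set is $0$. Two words in $F_2$ which induce the same measure on $U(n)$ for infinitely many $n$ have the same width.
\end{cor}

\subsection{Stable class functions}

The function $\psi_k=|H_k|^2-|H_{k-1}|^2$ is the stable irreducible character of highest weight $(k,0,\dots,0,-k)$. Theorem \ref{thm:pole} shows that $\EE_w[\psi_k]$ has a pole at $1-kd$ whenever $k_0$ divides $k$, and we obtain:

\begin{cor}
If $w$ is balanced, then for infinitely many $k$ there are $C\neq0$ and $j\in\ZZ$, depending on $k$ and $w$, such that $\EE_w[\psi_k]\sim Cn^{-j}$ as $n\to\infty$.
\end{cor}

Puder and Shomroni conjectured a formula for the slowest decay rate of a non-trivial stable character \cite[Section 1.3]{PS}. They observed that their formula would make this rate finite for all non-primitive words, and so would settle Question \ref{q:main}. Our results prove the finiteness in rank two. They do not identify the rate.

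\begin{remark}
No bounded set of values of $k$ suffices. For $w=xyx^jy^{-1}$ with $j\ge2$, integration over $y$ gives $\EE_w[\psi_k]=\EE[\psi_k(X)\psi_k(X^j)]/\dim\psi_k$, where $X$ is Haar-random. By Theorem \ref{thm:DS} below, this vanishes for $1\le k<j$.
\end{remark}

\subsection{Similar phenomena in other families of groups}

For symmetric groups, the rank two case was proved by Puder \cite{Pud} before the general theorem of \cite{PP}. For the groups $GL_n(\mathbb F_q)$ with $q$ fixed, it is due to Ernst-West, Puder and Seidel \cite{EPS}. Both proofs compute a leading term as $n\to\infty$. Our argument is of a different kind, and it covers all the compact classical groups.

\begin{thm}\label{thm:classical}
Theorem \ref{thm:prim} remains true with $U(n)$ replaced by $SU(n)$, $O(n)$, $SO(n)$ or $Sp(n)$.
\end{thm}

\subsection{Structure of the paper}

Section \ref{sec:overview} outlines the argument. Section \ref{sec:review} recalls two integration formulas and computes the coefficient of the outermost pole. Section \ref{sec:cuts} translates the width into a connectivity property. Section \ref{sec:positive} writes the coefficient as a sum of non-negative terms, and Section \ref{sec:nonvanishing} finds a non-zero term and proves the results for $U(n)$. The other groups are treated in Section \ref{sec:orth}.

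\section{Overview of the proof}\label{sec:overview}

The commutator has $\EE_{[x,y]}[|\tr|^2]=1+\frac1{n^2-1}$. One can see that this is not the Haar value from its behaviour at infinity, or from its pole at $n=-1$. It is the second observation that we generalize.

Put $D=kd$. Integrating over the matrix of a link produces Weingarten functions of $S_D$. These take different values on different permutations, but they all have the same residue at $n=1-D$. Taking this residue amounts to replacing the matrix of the link by a Gaussian matrix of rank one. The petals create no poles, however often $w$ crosses them, because the traces of powers of a single Haar matrix have exactly Gaussian moments. This is the reason for using petal graphs.

The residue is then a product, over the vertices, of polynomials in $n$ evaluated at $1-D$. Each polynomial counts circuit decompositions of a graph, and a circuit which does not wind around the petal has weight $n$. At negative $n$ this is an alternating sum. We remove the signs by a change of variables, namely the triangular (Wiener--Hopf) factorization of a periodic matrix. Its Jacobian cancels the Gaussian contribution of the petal, and all that remains of $n$ is a factor with exponent $n+D-1$. At $n=1-D$ this factor disappears.

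The surviving terms describe periodic ways of splitting off the vertices of an infinite Whitehead graph without creating loops. The minimality in the definition of the width makes this graph $d$-edge-connected, and a theorem of Lov\'asz then supplies such a splitting.

The closest precedent is the Martin invariant of a finite regular graph, studied by Bouchet and Ghier \cite{BG} and by Panzer and Yeats \cite{PY}. It is a derivative of the circuit partition polynomial at a negative dimension, and it is positive exactly when the edge-connectivity equals the degree \cite[Theorem 1.2]{PY}. That theorem suggested our approach, and our residue can be viewed as an analogue for graphs with a $\ZZ$-action. The link between triangular factorization and the constant in the strong Szeg\H{o} theorem is classical; see for example \cite{BW}. Edge-connectivity of Whitehead graphs was used by Kim and Oum \cite{KO} to construct surface subgroups.

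In higher rank, a word which is not balanced may cross different links different numbers of times. The links then have their outermost poles at different places, and we do not know how to control the signs.

\section{A review of word measures on unitary groups}\label{sec:review}

We use two standard formulas.

\begin{thm}[\cite{CS}]\label{thm:Wg}
Let $U\in U(n)$ be Haar-random and let $n\ge D$. Then
\[
\EE\Big[\prod_{a=1}^D U_{i_aj_a}\overline{U_{i'_aj'_a}}\Big]=\sum_{\sigma,\tau\in S_D}\Wg(\tau\sigma^{-1})\prod_{a=1}^D\delta_{i_a,i'_{\sigma(a)}}\delta_{j_a,j'_{\tau(a)}},
\]
where
\[
\Wg(\sigma)=\frac1{D!}\sum_{\lambda\vdash D}\frac{\chi^\lambda(1)\chi^\lambda(\sigma)}{\prod_{(i,j)\in\lambda}(n+j-i)}.
\]
\end{thm}

\begin{thm}[\cite{DS}]\label{thm:DS}
Let $X\in U(n)$ be Haar-random. Every fixed mixed moment of the variables $\tr X^j$, $j\ge1$, and their conjugates equals, for large $n$, the corresponding moment of independent centered complex Gaussians of variance $j$.
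\end{thm}

From now on $w$ is balanced of width $d$, and $\Om$ is a petal graph with $\ell$ links, each crossed $d$ times. Place independent Haar matrices $U_e$ on the links and $X_v$ on the petals, and let $W$ be their product along the path of $w$. Up to conjugation, $W$ has law $\mu_{w,U(n)}$.

Each link has two ends, which we call \emph{half-links}. Between two consecutive crossings of links, the path arrives at a vertex $v$ through a half-link $h$, winds $j\in\ZZ$ times around the petal, and leaves through a half-link $h'$. We call $(h,h',j)$ a \emph{turn} at $v$, and count turns with multiplicity. As the path is reduced, $j\neq0$ whenever $h=h'$.

Attach to the half-links independent standard complex Gaussian vectors $z_h\in\CC^n$, and set
\begin{equation}\label{eq:Nv}
N_v(n)=\EE\Big[\prod_{\text{turns }(h,h',j)\text{ at }v}\big|z_h^*X_v^jz_{h'}\big|^{2k}\Big].
\end{equation}
By Wick's formula and Theorem \ref{thm:DS}, this agrees with a polynomial in $n$ for large $n$. We use the same symbol for the polynomial.

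\begin{prop}\label{prop:residue}
Let $D=kd$. All poles of $\EE_w[|H_k|^2]$ are integers in $[1-D,D-1]$, and
\[
\lim_{n\to1-D}(n+D-1)^\ell\,\EE_w[|H_k|^2]=\Big(\frac{(-1)^{D-1}}{D!\,(D-1)!}\Big)^{\ell}\prod_vN_v(1-D).
\]
\end{prop}
\begin{proof}
For every link $e$, the function $|H_k(W)|^2$ is a homogeneous polynomial of degree $D$ in the entries of $U_e$, and of degree $D$ in their conjugates. Expand $H_k$ in traces of powers and apply Theorem \ref{thm:Wg} to each link. Fix a choice $\boldsymbol\sigma=(\sigma_e,\tau_e)_e$ of permutations. Summing over the matrix indices leaves a linear combination of products of traces of powers of the $X_v$. By Theorem \ref{thm:DS}, its expectation is a polynomial $P_{\boldsymbol\sigma}(n)$ for large $n$. Thus
\[
\EE_w[|H_k|^2]=\sum_{\boldsymbol\sigma}P_{\boldsymbol\sigma}(n)\prod_e\Wg(\tau_e\sigma_e^{-1}).
\]
This gives the first assertion. The only partition of $D$ with a cell of content $D-1$ is $(D)$, whose character is trivial. So $\Wg(\sigma)$ has a simple pole at $1-D$, with residue $(-1)^{D-1}/(D!(D-1)!)$ for every $\sigma$.

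It remains to compute $\sum_{\boldsymbol\sigma}P_{\boldsymbol\sigma}(n)$. Replace $U_e$ by $z_hz_{h'}^*$, where $e$ runs from $h$ to $h'$, and replace $U_e^{-1}=U_e^*$ by the adjoint of this matrix. Wick's formula for the entries of $z_hz_{h'}^*$ is the formula of Theorem \ref{thm:Wg} with $\Wg$ replaced by $1$. Hence $\sum_{\boldsymbol\sigma} P_{\boldsymbol\sigma}(n)=\EE|H_k(W')|^2$, where $W'$ is the new product. This matrix has rank at most one, so $H_k(W')=(\tr W')^k$. Its trace is the product of $z_h^*X_v^jz_{h'}$ over all turns. Different vertices involve independent variables, and the expectation is $\prod_vN_v(n)$.
\end{proof}

\section{Algebraic properties of Whitehead graphs}\label{sec:cuts}

Fix a vertex $v$ and number its half-links $0,\dots,q-1$. The \emph{Whitehead graph} $\Gamma$ at $v$ has vertex set $\ZZ$. For every turn $(h,h',j)$ at $v$ and every $i\in\ZZ$, it has an edge joining $h+qi$ to $h'+q(i+j)$. It is a $d$-regular multigraph without loops, invariant under translation by $q$. We fix $b\ge1$ such that the two ends of every edge are at distance at most $b$.

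For $S\subseteq\ZZ$, let $\delta(S)$ be the number of edges with exactly one end in $S$. We have the usual inequality
\begin{equation}\label{eq:submod}
\delta(S\cap S')+\delta(S\cup S')\le\delta(S)+\delta(S').
\end{equation}
Call $S$ a \emph{lower set} if it is bounded above and contains all sufficiently negative integers. The next lemma is the only place where we use that $d$ is the width.

\begin{lemma}\label{lem:cuts}
If $S$ is a lower set or a non-empty finite set, then $\delta(S)\ge d$.
\end{lemma}
\begin{proof}
Given integers $\tau_0,\dots,\tau_{q-1}$, we can change the marking by sliding each half-link $h$ around the petal $\tau_h$ times. A turn $(h,h',j)$ becomes $(h,h',j+\tau_h-\tau_{h'})$, and the path stays reduced. The graph $\Gamma$ is replaced by its image under $h+qi\mapsto h+q(i-\tau_h)$.

Let $S$ minimize $\delta$ among lower sets. By \eqref{eq:submod}, the union of two minimizers is a minimizer. The union of the sets $S-qi$ over $i\ge0$ is a finite union, since $S-qi\subseteq S$ for large $i$. So we may assume that $S-q\subseteq S$, that is, $S=\{h+qi:i\le\tau_h\}$ for some integers $\tau_h$. After sliding, $S=(-\infty,q)$. Then $\delta(S)$ is the sum of $|j|$ over the turns at $v$, which is the number of crossings of the petal. Hence $\delta(S)\ge\wid(w)=d$.

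Now let $S$ minimize $\delta$ among non-empty finite sets, and let it have the fewest elements among the minimizers. If $S$ met $S'=S+qi$ for some $i\ne0$, we would have $\delta(S\cap S')>\delta(S)$ and $\delta(S\cup S')\ge\delta(S)$, contrary to \eqref{eq:submod}. So $S$ meets each residue class modulo $q$ at most once, and after sliding it is a set of half-links, $S\subseteq[0,q)$. Move these half-links to a new vertex, and join that vertex to $v$ by a new edge. This gives a marked graph. The reduced path crosses the new edge once for each turn with exactly one of $h,h'$ in $S$, twice for each turn with $h,h'\in S$ and $j\neq0$, and at no other time. The total is $\delta(S)$, so again $\delta(S)\ge d$.
\end{proof}

\section{A positive formula for the residue}\label{sec:positive}

\subsection{Periodic matrices}

Let $\B$ be the space of matrices $M=(M_{xy})_{x,y\in\ZZ}$ with $M_{x+q,y+q}=M_{xy}$, and with $M_{xy}=0$ for $|x-y|>b$. The \emph{symbol} of a periodic matrix is the $q\times q$ matrix $M(\zeta)$ with entries $\sum_jM_{h,h'+qj}\zeta^j$. Symbols multiply as the matrices do.

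An \emph{arc} is a pair $[x,y]$ with $0<|x-y|\le b$, taken modulo simultaneous translation by $q$. The arcs form a finite set $\A$, which indexes the off-diagonal coordinates of $\B$. For $a=[h,h'+qj]$ with $0\le h,h'<q$, put $Z_a=z_h^*X^jz_{h'}$, where $X=X_v$. For $m\in\ZZ_{\ge0}^\A$, let $N_m(n)$ be the polynomial which equals $\EE[\prod_aZ_a^{m_a}]$ for large $n$. We write $m!=\prod_a m_a!$ and $D_h=\sum_ym_{[h,y]}$.

Let $\mathbf m_{[x,y]}$ be the number of edges of $\Gamma$ between $x$ and $y$. Since $\overline{Z_{[x,y]}}=Z_{[y,x]}$, we have
\begin{equation}\label{eq:Nm}
N_v=N_{k\mathbf m},
\end{equation}
and for $m=k\mathbf m$ every $D_h$ equals $kd=D$.

Let $s\in\B$ be small with zero diagonal, and expand
\[
-\log\det(1-s(\zeta))=\sum_{j\in\ZZ}c_j\zeta^j\qquad(|\zeta|=1).
\]
For fixed $X$, the Gaussian integral of $\exp(\sum_as_aZ_a)$ is the product of $\det(1-s(\zeta))^{-1}$ over the eigenvalues $\zeta$ of $X$. This product equals $\exp(\sum_jc_j\tr X^j)$. Applying Theorem \ref{thm:DS} to each coefficient gives
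\begin{equation}\label{eq:gf}
\sum_m\frac{N_m(n)}{m!}s^m=\exp\Big(nc_0+\sum_{j\ge1}jc_jc_{-j}\Big).
\end{equation}

\subsection{A change of variables}

Let $\gamma\in\B$ be small with zero diagonal. Write $\gamma=\alpha+\beta$, with $\alpha$ strictly upper triangular and $\beta$ strictly lower triangular. Define
\[
u=1+\diag(\alpha\beta),\qquad Q=\alpha\beta-\diag(\alpha\beta),\qquad t=\gamma-Q,\qquad s=u^{-1}t.
\]
All these matrices lie in $\B$. We write $u_0,\dots,u_{q-1}$ for the diagonal entries of $u$. The map $\gamma\mapsto s$ is tangent to the identity at $0$, and
\begin{equation}\label{eq:factor}
1-s=u^{-1}(1-\alpha)(1-\beta).
\end{equation}

A \emph{$j$-chain}, for $j\ge1$, is a non-empty set $S\subseteq\ZZ$ with $S+qj=S$. Let $x^+$ be the successor of $x$ in $S$. The $\alpha$-weight of $S$ is the product of $\alpha_{x,x^+}$ over $x\in S\cap[0,qj)$, and its $\beta$-weight is the product of $\beta_{x^+,x}$ over the same points. Let $P_j$ and $P'_j$ be the total $\alpha$-weight and $\beta$-weight of all $j$-chains. We claim that
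\begin{equation}\label{eq:cj}
c_0=\sum_h\log u_h,\qquad c_j=P_j/j,\qquad c_{-j}=P'_j/j\qquad(j\ge1).
\end{equation}
Indeed, $-\log\det(1-\alpha(\zeta))=\sum_{\nu\ge1}\frac1\nu\tr\alpha(\zeta)^\nu$. The coefficient of $\zeta^j$ in $\tr\alpha(\zeta)^\nu$ is the weight of the sequences $x_0<\dots<x_\nu=x_0+qj$ with $x_0\in[0,q)$. In particular only positive $j$ occur. Allowing $x_0\in[0,qj)$ multiplies this weight by $j$, and counts $\nu$ times each $j$-chain with $\nu$ points per period. So the series is $\sum_{j\ge1} P_j\zeta^j/j$. The same argument applies to $\beta$, and \eqref{eq:cj} follows from \eqref{eq:factor}.

For $M\in\B$, let $M_>$, $M_0$ and $M_<$ be its strictly upper, diagonal and strictly lower parts. Define a linear operator $T$ on $\B$ by
\[
T(M)=(M_>+M_0)\beta+\alpha M_<.
\]

\begin{lemma}\label{lem:det}
We have $\det(1-T)=\exp\big(-\sum_{j\ge1}jc_jc_{-j}\big)$.
\end{lemma}
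\begin{proof}
The matrix entries of $T$ describe moves on pairs $(x,y)$ with $|x-y|\le b$. If $y\ge x$, the pair moves to $(x,y')$ with $y'<y$, with weight $\beta_{yy'}$. If $y<x$, it moves to $(x',y)$ with $x'<x$, with weight $\alpha_{x'x}$. So $\tr T^\nu$ is the total weight of the sequences of $\nu$ moves which start at a pair $(x,y)$ with $\max(x,y)\in[0,q)$, and end at $(x-qj,y-qj)$ for some $j\ge1$.

Fix $j$, and extend such a sequence periodically in both directions. The values taken by the two coordinates form two $j$-chains $S$ and $S'$. Conversely, two $j$-chains with gaps at most $b$ come from exactly one bi-infinite sequence of moves: their points are vacated in decreasing order, the point of $S'$ going first in case of a tie. The bound on the gaps keeps $|x-y|\le b$ throughout. The weight of one period is the $\alpha$-weight of $S$ times the $\beta$-weight of $S'$.

The point vacated by a move is $\max(x,y)$. Hence exactly $\nu$ of the pairs in the sequence have $\max(x,y)\in[0,qj)$, where $\nu$ is the number of moves in a period. Counting starting points as in the proof of \eqref{eq:cj}, we get
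\[
-\log\det(1-T)=\sum_{\nu\ge1}\frac{\tr T^\nu}\nu=\sum_{j\ge1}\frac{P_jP'_j}{j}=\sum_{j\ge1}jc_jc_{-j}.\qedhere
\]
\end{proof}

We write $\Res$ for the integral over a small torus $\{|\gamma_a|=\varepsilon \text{ for all } a\}$ against $\prod_a\frac{d\gamma_a}{2\pi i}$.

\begin{prop}\label{prop:formula}
For every $m\in\ZZ_{\ge0}^\A$ and every $n\in\CC$,
\[
\frac{N_m(n)}{m!}=\Res\ \frac{\prod_hu_h^{\,n+D_h-1}}{\prod_at_a^{\,m_a+1}}.
\]
\end{prop}
\begin{proof}
We first find the Jacobian $J=\det(\partial s/\partial\gamma)$. For a periodic diagonal matrix $g$, let
\[
\Psi(g,\gamma)=g(1-\alpha)(1-\beta)\in\B.
\]
We compute the Jacobian of $\Psi$ at $g=1$ in two ways. Its differential sends $(\dot g,\dot\gamma)$ to $(1-T)M$, where $M=\dot g(1-\alpha)-\dot\gamma$. So the Jacobian is $\pm\det(1-T)$. On the other hand, $\Psi$ is the composition of $(g,\gamma)\mapsto(gu,s)$ with $(g',s)\mapsto g'(1-s)$. These maps have Jacobians $J\prod_h u_h$ and $\pm\prod_h u_h^{2b}$. Comparing signs at $\gamma=0$, we obtain
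\begin{equation}\label{eq:jac}
J=\det(1-T)\prod_hu_h^{-2b-1}.
\end{equation}

Since $s_a=\gamma_a+O(|\gamma|^2)$, Jacobi's residue formula (see \cite{Ges}) says that the coefficient of $s^m$ in a holomorphic germ $\Phi$ is $\Res\big(\Phi J/\prod_as_a^{m_a+1}\big)$. Take $\Phi$ to be the right side of \eqref{eq:gf}. By \eqref{eq:cj}, \eqref{eq:jac} and Lemma \ref{lem:det},
\[
\Phi J=\prod_hu_h^{\,n-2b-1}.
\]
Each row has $2b$ arcs, so $\prod_as_a^{m_a+1}=\prod_at_a^{m_a+1}\prod_hu_h^{-D_h-2b}$. The formula follows.
\end{proof}

\subsection{Peaks}

A \emph{peak} is a triple $(x,p,y)$ with $x\neq y$ and $p-b\le x,y<p$, taken modulo translation by $q$. It \emph{consumes} the arcs $[x,p]$ and $[p,y]$, and it \emph{produces} the arc $[x,y]$. A finite multiset of peaks \emph{absorbs} $m$ if, for every arc $a$, the number of times $a$ is consumed exceeds the number of times it is produced by exactly $m_a$.

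\begin{cor}\label{cor:positive}
Suppose that $D_h=D$ for all $h$. Then $N_m(1-D)\ge0$, with strict inequality if and only if some multiset of peaks absorbs $m$.
\end{cor}
\begin{proof}
At $n=1-D$ the numerator in Proposition \ref{prop:formula} is $1$. On a small torus we may expand each $(\gamma_a-Q_a)^{-m_a-1}$ in powers of $Q_a/\gamma_a$. This gives
\begin{equation}\label{eq:positive}
\frac{N_m(1-D)}{m!}=\sum_{\rho\in\ZZ_{\ge0}^\A}\ \prod_a\binom{m_a+\rho_a}{\rho_a}\cdot\Big(\text{coefficient of }\gamma^{m+\rho}\text{ in }\prod_aQ_a^{\rho_a}\Big).
\end{equation}
Now $Q_{[x,y]}$ is the sum of $\gamma_{[x,p]}\gamma_{[p,y]}$ over the peaks producing $[x,y]$. So all terms are non-negative. The term of $\rho$ is positive exactly when some multiset of peaks produces $\rho$ and consumes $m+\rho$.
\end{proof}

\begin{example}
Take $w=[x,y]$, with $x$ the petal and $y$ the link, and let $k=1$. Then $q=2$, and $\Gamma$ joins each integer $i$ to $i+2$. The four peaks $(p-2,p,p-1)$ and $(p-1,p,p-2)$, for $p=0,1$, absorb $\mathbf m$. Directly,
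\[
N_v(n)=\EE\big(|\tr X|^2+n\big)^2=n^2+2n+2,
\]
so $N_v(-1)=1$. Proposition \ref{prop:residue} gives the residue $-\frac12$, which is indeed the residue of $1+\frac1{n^2-1}$ at $n=-1$.
\end{example}

\section{Non-vanishing of the residue}\label{sec:nonvanishing}

To \emph{split off} a vertex $p$ of a multigraph is to partition the edges at $p$ into pairs, replace each pair $xp,py$ by an edge $xy$, and delete $p$.

\begin{thm}[Lov\'asz, {\cite[Problem 6.53]{Lov}}]\label{thm:lovasz}
Let $p$ be a vertex of even degree, carrying no loops, in a finite $c$-edge-connected multigraph with at least three vertices, where $c\ge2$. Then $p$ can be split off so that the resulting multigraph is $c$-edge-connected.
\end{thm}

\begin{prop}\label{prop:absorb}
There are $\kappa\ge1$ and a multiset of peaks, invariant under $(x,p,y)\mapsto(y,p,x)$, which absorbs $2\kappa\mathbf m$.
\end{prop}
\begin{proof}
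Let $2\Gamma$ be $\Gamma$ with every edge doubled, and let $L>b$ be large. Contract $(-\infty,0]$ to a vertex $-\infty$, contract $(L,\infty)$ to a vertex $+\infty$, and discard loops. All degrees in the resulting finite graph are even. Every cut in it comes from a non-empty finite set or from a lower set. By Lemma \ref{lem:cuts}, it is $2d$-edge-connected.

Using Theorem \ref{thm:lovasz}, split off $+\infty$, and then $L,L-1,\dots,b+1$ in this order, keeping the graph $2d$-edge-connected. An integer vertex has degree $2d$ for as long as it is present. It therefore never acquires a loop, since fewer than $2d$ edges would then leave it.

Consider the graph just after all vertices above $p$ have been removed, where $b\le p\le L$. It consists of the original edges with both ends at most $p$, together with a multiset $C_p$ of new edges. The new edges have both ends in $(p-b,p]$. This holds for $p=L$ because the neighbours of $+\infty$ lie in $(L-b,L]$. It passes from $p$ to $p-1$ because the neighbours of $p$ lie in $[p-b,p)$. In particular, a pair of edges $xp,py$ used in splitting off $p$ gives a peak $(x,p,y)$.

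The degrees are bounded, so the translate $C_p-p$ takes a number of values bounded independently of $L$. For large $L$ we can thus find $p'<p$ with $p-p'=q\kappa$ and $C_p-p=C_{p'}-p'$. Look at the splittings at $p,p-1,\dots,p'+1$. The edges they consume, together with $C_{p'}$, are exactly the following: the edges they produce, the edges of $C_p$, and the edges of $2\Gamma$ whose larger end is in $(p',p]$. Modulo translation by $q$, the multisets $C_p$ and $C_{p'}$ cancel, and the last family contains each edge orbit of $\Gamma$ exactly $2\kappa$ times. Taking both $(x,p'',y)$ and $(y,p'',x)$ for each pair $xp'',p''y$ used in these splittings gives the required multiset.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pole}]
The first part is contained in Proposition \ref{prop:residue}. Let $k_0$ be a common multiple of the numbers $2\kappa$ given by Proposition \ref{prop:absorb} at the vertices of $\Om$, and let $k$ be a positive multiple of $k_0$. At each vertex, a multiple of the multiset found there absorbs $k\mathbf m$. By \eqref{eq:Nm} and Corollary \ref{cor:positive}, $N_v(1-kd)>0$ for all $v$. The limit in Proposition \ref{prop:residue} is therefore non-zero.
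\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prim} and Corollary \ref{cor:width}]
If $w$ is balanced, Theorem \ref{thm:pole} gives a $k$ for which $\EE_w[|H_k|^2]$ is a non-constant rational function. It takes the Haar value $1$ for only finitely many $n$. The formula for the width follows from the two parts of the same theorem.

By Claim \ref{clm:rank2}, only the words of width $0$ in $F_2$ remain. Such a word is automorphic to a power $x^j$ of a generator. By Theorem \ref{thm:DS} its moments are polynomials in $n$, so they have no poles. If it is not primitive, then $|j|\ne1$. For large $n$, $\EE_w[|\tr|^2]$ is then $|j|\geq2$, or $n^2$ if $j=0$, and so differs from $1$.
\end{proof}

\section{Orthogonal and symplectic groups}\label{sec:orth}

We now prove Theorem \ref{thm:classical}. The argument for $O(n)$ is the symmetric version of the one above, and the remaining groups reduce to $U(n)$ or $O(n)$.

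We need the orthogonal forms of the two formulas in Section \ref{sec:review}. First, for even $D$ and large $n$, the integral of a product of $D$ entries of a Haar orthogonal matrix is a sum over pairs $(\sigma,\tau)$ of perfect matchings, one for the row indices and one for the column indices. The weight of a pair is
\[
\Wg^O(\sigma,\tau)=\frac{2^{D/2}(D/2)!}{D!}\sum_{\lambda\vdash D/2}\frac{\chi^{2\lambda}(1)\,\omega^\lambda(\sigma^{-1}\tau)}{\prod_{(i,j)\in\lambda}(n+2j-i-1)},
\]
where the $\omega^\lambda$ are the zonal spherical functions, and $\omega^{(D/2)}=1$ \cite{CM}. Second, for Haar-random $X\in O(n)$ and large $n$, any fixed moment of the $\tr X^j$ equals that of independent real Gaussians of variance $j$. Their mean is $1$ for even $j$ and $0$ for odd $j$ \cite{DS}.

\begin{prop}\label{prop:orth}
Let $w$ be balanced of width $d$, let $k$ be a positive multiple of the even number $k_0$ chosen above, and let $D=kd$. Then the rational function $\int H_k\,d\mu_{w,O(n)}$ has a pole of order $\ell$ at $n=2-D$.
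\end{prop}
\begin{proof}
\emph{The residue.} Only $\lambda=(D/2)$ gives $\Wg^O$ a pole at $2-D$. The pole is simple, with a non-zero residue that does not depend on $(\sigma,\tau)$. We argue as in Proposition \ref{prop:residue}, now with real Gaussian vectors $z_h$. The coefficient of $(n+D-2)^{-\ell}$ is a non-zero constant times $\prod_vN^O_v(2-D)$, where
\[
N^O_v(n)=\EE\Big[\prod_{\text{turns at }v}(z_h^{\mathsf T}X_v^jz_{h'})^k\Big].
\]

Fix $v$, and let $\A^+$ be the set of arcs $[x,y]$ with $x<y$. We now have $Z_{[x,y]}=Z_{[y,x]}$, so $N^O_v=\EE[\prod_{a\in\A^+}Z_a^{m_a}]$ with $m=k\mathbf m$. For symmetric $s$, the Gaussian integral of $\exp(\sum_{a\in\A^+}s_aZ_a)$ is $\exp(\frac12\sum_{j\in\ZZ}c_j\tr X^j)$, and $c_j=c_{-j}$. Hence $N^O_v(n)/m!$ is the coefficient of $s^m$ in
\begin{equation}\label{eq:gfO}
\Phi=\exp\Big(\frac n2c_0+\frac12\sum_{j\ge1}jc_j^2+\sum_{j\ge1}c_{2j}\Big).
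\end{equation}
Here and below, monomials and factorials run over $\A^+$.

\emph{The change of variables.} Take $\beta=\alpha^{\mathsf T}$, define $u$, $Q$ and $t$ as before, and put $s=u^{-1/2}tu^{-1/2}$. Then \eqref{eq:cj} still holds, with $P'_j=P_j$. Define
\[
\widetilde T(M)=(M_>+\tfrac12M_0)\alpha^{\mathsf T}+\alpha(M_<+\tfrac12M_0)\qquad(M\in\B).
\]
This operator commutes with the transposition $\theta$. Let $T^+$ be its restriction to the symmetric matrices, so that $\tr (T^+)^\nu=\frac12(\tr\widetilde T^\nu+\tr\theta\widetilde T^\nu)$.

The moves of $\widetilde T$ are those in Lemma \ref{lem:det}, except that at a tie either coordinate may move first, with a factor $\frac12$. The other coordinate must move next, so the two choices together have the weight they had before. Therefore $\sum_\nu\frac1\nu\tr\widetilde T^\nu=\sum_jP_j^2/j$.

The trace of $\theta\widetilde T^\nu$ counts sequences of moves from $(x,y)$ to $(y-qj,x-qj)$ with $j\geq1$. Extending such a sequence by this symmetry gives a $2j$-chain $S$ for the first coordinate, and the chain $S-qj$ for the second. Conversely, every $2j$-chain $S$ of non-zero weight arises in this way. Summed over the choices at ties, the $\nu$ moves have the $\alpha$-weight of $S$. Again exactly $\nu$ of the pairs have $\max(x,y)\in[0,qj)$. So $\sum_\nu\frac1\nu\tr\theta\widetilde T^\nu=\sum_jP_{2j}/j$, and altogether
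\begin{equation}\label{eq:detO}
-\log\det(1-T^+)=\frac12\sum_{j\ge1}jc_j^2+\sum_{j\ge1}c_{2j}.
\end{equation}

Next consider $\Psi(g,\alpha)=g(1-\alpha)(1-\alpha^{\mathsf T})g$ at $g=1$. Its differential is $(1-T^+)(Y+Y^{\mathsf T})$, where $Y=\dot g(1-\alpha)-\dot\alpha$. So its Jacobian is $\pm2^q\det(1-T^+)$. It is also the composition of $(g,\alpha)\mapsto(gu^{1/2},s)$ with $(g',s)\mapsto g'(1-s)g'$. These maps have Jacobians $J\prod_h u_h^{1/2}$ and $\pm2^q\prod_h u_h^{b+1/2}$, where $J=\det(\partial s/\partial\alpha)$. Thus $J=\det(1-T^+)\prod_h u_h^{-b-1}$, and \eqref{eq:gfO} and \eqref{eq:detO} give $\Phi J=\prod_hu_h^{n/2-b-1}$. Finally, $\prod s_a^{m_a+1}=\prod t_a^{m_a+1}\prod_hu_h^{-D/2-b}$. Jacobi's formula yields
\[
\frac{N^O_v(n)}{m!}=\Res\ \frac{\prod_hu_h^{(n+D-2)/2}}{\prod_{a\in\A^+}t_a^{\,m_a+1}}.
\]

\emph{Positivity.} At $n=2-D$ we obtain the sum \eqref{eq:positive} over $\A^+$, with $Q_{[x,y]}=\sum_p\alpha_{xp}\alpha_{yp}$. All its terms are non-negative. Take the multiple of the symmetric multiset in Proposition \ref{prop:absorb} which absorbs $k\mathbf m$, and keep the peaks with $x<y$. They give a positive term. Hence $N^O_v(2-D)>0$ for every $v$.
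\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classical}]
For even $k$, the Haar integral of $H_k$ over $O(n)$ is $1$. So Proposition \ref{prop:orth} proves the theorem for $O(n)$ and balanced $w$. For $w=x^j$ with $|j|\ne1$, the second moment of the trace is at least $2$ for large $n$, while its Haar value is $1$. By Claim \ref{clm:rank2}, this covers all non-primitive words in $F_2$.

A polynomial of degree less than $n$ in the matrix entries has the same integral over $SO(n)$ as over $O(n)$, which settles $SO(n)$. The function $|H_k(w)|^2$ does not change when the generators are multiplied by unit scalars. It therefore has the same expectation over $SU(n)$ as over $U(n)$, which settles $SU(n)$.

For $Sp(n)$ we use the duality of Magee and Puder \cite[Theorem 1.2]{MP2}. For large $n$, the expectation over $Sp(n)$ of a product of $p$ traces of words is $(-1)^p$ times the corresponding rational function for the orthogonal groups, evaluated at $-2n$. If $w$ induced the Haar measure on $Sp(n)$ for infinitely many $n$, all its orthogonal moments would coincide, as rational functions, with those of a primitive word. We have just shown that they do not.
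\end{proof}

\end{document}
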